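\documentclass[leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\stmt}[2]{\par\bigskip\noindent{\bf #1}~~{\it #2}\par\bigskip}
\newcommand{\pf}{\noindent{\bf Proof}: }
\newcommand{\done}{\ \ \rule{1ex}{1ex}\par\medskip}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\title{A generic sphere of revolution is spectrally determined among all closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A closed Riemannian manifold with the same Laplace spectrum as a Baire generic smooth sphere of revolution is isometric to it.
\end{abstract}

\section{Introduction}

We ask whether a rotationally invariant metric on $S^2$ can be recognized from its eigenvalues when nothing is assumed about the competing manifold. Let $g_0$ be the round metric and $z$ the height function. By uniformization, every smooth sphere of revolution is isometric to a metric $g=e^{2\phi(z)}g_0$, with $\phi$ in the Fr\'echet space $\cS=C^\infty([-1,1])$. We identify $\phi$ with $g$, and write $\Spec$ for the spectrum, with multiplicities, of the Laplacian $\Delta\ge0$.

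\stmt{Theorem I}{The class $\cS^*$ of Definition (0.1) is residual in $\cS$. If $g\in\cS^*$ and $(M,h)$ is any closed smooth Riemannian manifold with $\Spec(M,h)=\Spec(S^2,g)$, then $(M,h)$ is isometric to $(S^2,g)$.}

Zelditch [Z] proved that two isospectral spheres of revolution are isometric if both are real analytic, have one equator, satisfy a twist condition and have simple length spectrum. He asked whether the symmetry assumption on the second metric can be dropped, whether smoothness can replace analyticity, and whether several equators can be allowed. Theorem I answers the three questions together for generic smooth $g$. No hypothesis is placed on $h$, so its rotational symmetry is part of the conclusion. In particular, spectrally determined metrics are dense both among convex surfaces of revolution and among those with hyperbolic waists.

To state the hypotheses on $g$, write
\[ g=dr^2+a(r)^2d\theta^2\quad(0\le r\le L),\qquad \kappa=a'/a .\]
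Let $I_*>0$ be the least critical value of $a$. A geodesic with Clairaut constant $I\in(0,I_*)$ oscillates between the two parallels on which $a=I$. We denote by $\Theta(I)$ the increase of $\theta$ in one full oscillation. For any metric $h$ on $S^2$, with Gauss curvature $K$, put
\[ \Phi_h=(K,\Delta K,\Delta^2K):S^2\to\mathbb{R}^3 .\]
Call $u\in C^\infty(S^2)$ {\it balanced} if the area measure of $e^{2u}g_0$ has its center of mass at the origin of $\mathbb{R}^3$. Every metric on $S^2$ is isometric to $e^{2u}g_0$ for some balanced $u$ [On], [O.P.S.1]. Let $\Iso(\phi)$ be the set of balanced $u$ for which $e^{2u}g_0$ is isospectral to $e^{2\phi}g_0$.

\stmt{(0.1) Definition}{$\cS^*$ consists of the metrics $g=e^{2\phi}g_0\in\cS$ such that:\\
(i) $\kappa\kappa'\ne0$ almost everywhere on $(0,L)$;\\
(ii) $\Theta$ is not constant on any interval $(0,\epsilon)$;\\
(iii) $\Phi_g$, as a function of $r$, is injective on $[0,L]$, and $\Phi_g'\neq0$ on $(0,L)$;\\
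(iv) if $u\in\Iso(\phi)$ and $\phi_j\to\phi$ in $\cS$, there are $u_j\in\Iso(\phi_j)$ with $u_j\to u$ in $C^\infty$.}

Condition (ii) is a weak twist condition at the meridians. Condition (iv) says that the isospectral set varies continuously at $g$. It holds generically because of the compactness theorem of Osgood, Phillips and Sarnak [O.P.S.2] and Fort's theorem on semicontinuous maps [F].

The other earlier results on this problem also compare symmetric metrics with each other. Br\"uning and Heintze [B.H] treated smooth surfaces of revolution with a mirror symmetry. Dryden, Macedo and Sena-Dias [D.M.S] recovered a metric with one equator from the eigenvalues together with the weights of the circle action. Abbondandolo and Mazzucchelli [A.M] recently described the one-equator metrics with a given marked length spectrum, and found infinite dimensional families. Apart from the round metrics, we know of no published example of a sphere of revolution determined by its spectrum among all metrics. For plane domains, Hezari and Zelditch [H.Z] proved such a statement for nearly circular ellipses.

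The method of [Z] compares quantum normal forms, and an arbitrary $h$ is not known to have one. We work instead at times where the wave trace is smooth. We add to $g$ a very small invariant ripple of high frequency. By (iv), $h$ has a matching perturbation, and three heat invariants show that it contains a ripple of the same frequency and the same $L^2$ norm. A ripple contributes to the wave trace by reflecting geodesic loops at their corners. On $g$ each parallel reflects very many loops, and the ripple on $h$ has to reproduce all of their contributions. We show that it can do so only if $h$ looks like $g$ almost everywhere, in the following sense. A function or form is {\it flat} at a point if it vanishes there to infinite order.

\stmt{(0.2) Definition}{The metric $h$ {\em osculates} $g$ at $x$ if there is a smooth function $\varrho$ near $x$, with values in $(0,L)$, such that $|\nabla\varrho|_h^2-1$ and $\dv_h\nabla\varrho-\kappa(\varrho)$ are flat at $x$. The pair $(\nabla\varrho(x),\varrho(x))$ is then an {\em osculating element}.}

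\stmt{Main Lemma}{If $g\in\cS^*$ and $h$ is a metric on $S^2$ isospectral to $g$, then $h$ osculates $g$ at almost every point.}

The remaining step is geometric.

\stmt{Final Lemma}{If $g$ satisfies (iii) and a metric $h$ on $S^2$ osculates $g$ on a dense set, then $h$ is isometric to $g$.}

Two ideas behind the Main Lemma are well known. The wave trace is smooth away from the lengths of closed geodesics [D.G]. The wave kernel on the diagonal is governed by geodesic loops; see [S.Z], and [W.X] for an inverse problem with pointwise spectral data.

The natural conjecture is that {\it every} smooth sphere of revolution is spectrally determined, and we do not prove this. Condition (iv) comes from a category argument, and we cannot check it for a prescribed metric satisfying (i)--(iii). Since analytic metrics form a meagre subset of $\cS$, Theorem I does not contain the theorem of [Z], and it does not settle Zelditch's first question for analytic $g$.

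\section{Classical dynamics}

Throughout, $M=S^2$ is oriented, $dS$ denotes area, and vectors are identified with covectors by the metric in use. We often use the fact that a smooth function is flat at each density point of its zero set, and hence at almost every zero.

\subsection{Geodesic loops}

Let $h$ be any metric on $M$. At a point $n$ of the unit tangent bundle $SM$, let $n^\perp$ be the rotation of $n$ by $\pi/2$. The forms $\lambda=\langle n,dx\rangle$, $\eta=\langle n^\perp,dx\rangle$ and the connection form $\varpi$ satisfy
\[ d\lambda=\varpi\wedge\eta,\qquad d\eta=\lambda\wedge\varpi. \tag{1.1.1}\]

Let $c:[0,t]\to M$, $t>0$, be a unit speed geodesic with $c(t)=c(0)$. We cannot have $\dot c(t)=-\dot c(0)$, as this would force $\dot c(t/2)=0$. So if $c$ is not a closed geodesic, then for exactly one of its two orientations
\[ \dot c(0)=-\sin\alpha\; n+\cos\alpha\; n^\perp,\qquad \dot c(t)=\sin\alpha\; n+\cos\alpha\; n^\perp ,\]
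with $n\in SM$ and $0<\alpha<\pi/2$. We reserve the word {\it loop} for these oriented curves, and denote the set of loops by $\Lambda_h$. A loop is determined by $(n,\alpha,t)$.

A transverse self-crossing of a geodesic persists, uniquely and smoothly, on all nearby geodesics. Hence $\Lambda_h$ is a smooth surface, and $c\mapsto\dot c(0)$ immerses it in $SM$ transversally to the geodesic flow. The pull-back $\Omega$ of $d\lambda$ under this immersion therefore vanishes nowhere. We also regard $\lambda,\eta,\varpi$ as forms on $\Lambda_h$, pulled back by the map $n$.

\stmt{(1.1.2) Proposition}{On $\Lambda_h$ we have $dt=2\sin\alpha\,\lambda$ and $\Omega=d(\cos\alpha\,\eta)$. Moreover $\int_{\{t\le t_0\}}|\Omega|\le C(1+t_0)$.}

\pf The first variation formula gives $dt=\langle\dot c(t)-\dot c(0),dx\rangle=2\sin\alpha\,\lambda$. Thus $\langle\dot c(0),dx\rangle=-\frac12dt+\cos\alpha\,\eta$, and $\Omega$ is the differential of this form.

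Fix $s_0>0$ below the injectivity radius. The map $(c,s)\mapsto\dot c(-s)$ from $\{t\le t_0\}\times[0,s_0]$ to $SM$ pulls Liouville measure back to $|\Omega|\,ds$. Preimages of a vector correspond to transverse crossings of the arcs $[0,s_0]$ and $[0,t_0+s_0]$ of its geodesic. Two geodesic arcs of length $s_0$ cross transversally at most once. So there are at most $t_0/s_0+2$ preimages, and the bound follows.\done

\subsection{Long loops on a sphere of revolution}

Let $g$ satisfy (i)--(iii). A {\it band} is a compact interval $B\subset(0,L)$ on which $\kappa\kappa'\ne0$. We write $|B|$ for the $g$-area of $\{r\in B\}$. Fix a band $B$. By (ii) there is a compact interval $D\subset(0,\min(I_*,\min_Ba))$ on which $\Theta'\ne0$. Fix a nondegenerate compact interval $D'$ in its interior.

For $I\in D$ let $r_-<r_+$ be the roots of $a=I$, and put
\[ \vartheta(r,I)=2\int_{r_-}^r\frac{I\,dr}{a\sqrt{a^2-I^2}},\qquad
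\sigma(r,I)=2\int_{r_-}^r\frac{a\,dr}{\sqrt{a^2-I^2}} .\]
These are the change of $\theta$ and the length along a geodesic going from the parallel $r$ to $r_-$ and back. They are smooth for $r_-<r<r_+$. A full oscillation has length $T(I)=\sigma(r_+,I)$.

Let $\Gamma$ be the set of integer pairs $\gamma=(k,m)$ with $k\ge k_0$ and $2\pi m/k\in\Theta(D')$, where $k_0$ is large. There are $\asymp k$ values of $m$ for each $k$. For $r$ in a neighborhood of $B$, the equation
\[ k\Theta(I)+\vartheta(r,I)=2\pi m \tag{1.2.1}\]
has a unique solution $I_\gamma(r)\in D$. Since $\partial_r\vartheta>0$, we have $|I_\gamma'|\asymp1/k$. The geodesic which leaves $(r,\theta)$ toward $r_-$ with Clairaut constant $I_\gamma(r)$ forms a loop with $n=\partial_r$. Its angle $\alpha_\gamma(r)$ and length $\ell_\gamma(r)$ are given by
\[ b_\gamma:=\cos\alpha_\gamma=I_\gamma/a,\qquad \ell_\gamma=kT(I_\gamma)+\sigma(r,I_\gamma).\]
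These loops are parametrized by their base points, so they form an open set $\Lambda_\gamma\subset\Lambda_g$. On it, (1.1.2) reads
\[ \ell_\gamma'=2\sin\alpha_\gamma,\qquad \Omega=e_\gamma\,dS,\qquad e_\gamma:=b_\gamma'+\kappa b_\gamma=I_\gamma'/a. \tag{1.2.2}\]
Uniformly in $\gamma$ and $r\in B$, the angle $\alpha_\gamma$ stays in a compact subset of $(0,\pi/2)$, while $\ell_\gamma\asymp k$ and $|e_\gamma|\asymp1/k$. Since $\kappa\ne0$ on $B$, it follows that $\alpha_\gamma'\ne0$ if $k_0$ is large.

\stmt{(1.2.3) Proposition}{(a) At most $C$ of the plane curves $r\mapsto(\ell_\gamma(r),b_\gamma(r))$, $r\in B$, pass through a given point with a given tangent.\\
(b) For all $r\in B$ but at most one, every loop of $g$ based on the parallel $r$, with length $\ell_\gamma(r)$ and angle $\alpha_\gamma(r)$, lies in $\Lambda_\gamma$.}

\pf (a) Suppose the curves of $\gamma$ and $\tilde\gamma$ are tangent at the parameters $r$ and $\tilde r$. Then $k\asymp\tilde k$, and the values of $b$, $\ell'$ and $b'$ agree. By (1.2.2), $\kappa(r)-\kappa(\tilde r)=O(1/k)$. As $\kappa'\ne0$, we get $r-\tilde r=O(1/k)$, and so $I_\gamma(r)-I_{\tilde\gamma}(\tilde r)=O(1/k)$. Equality of the lengths now gives $k-\tilde k=O(1)$, and (1.2.1) gives $m-\tilde m=O(1)$.

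(b) Clairaut's integral forces $n=\pm\partial_r$. With the plus sign the loop is in $\Lambda_\gamma$. With the minus sign its length is $-\sigma(r,I_\gamma)$ modulo $T(I_\gamma)$, so that $\sigma(r,I_\gamma(r))/T(I_\gamma(r))=\frac12$. For large $k_0$ this quotient is strictly increasing in $r$.\done

\subsection{Resonant loops}

We return to an arbitrary metric $h$. For $\gamma\in\Gamma$, the {\it label} of a loop of $h$ with length near $\ell_\gamma(B)$ is $\rho=\ell_\gamma^{-1}(t)$. The set of {\it $\gamma$-resonant} loops is
\[ R_\gamma=\{c\in\Lambda_h:\ \rho\in B,\ \alpha=\alpha_\gamma(\rho)\}.\]
It is compact, and the map $(n,\rho):R_\gamma\to SM\times B$ is injective.

\stmt{(1.3.1) Proposition}{At almost every $c\in R_\gamma$ the base point map $\Lambda_h\to M$ is a local diffeomorphism. Regard $n$ and $\rho$ near $c$ as functions of the base point. Then, for almost every $c\in R_\gamma$, the field $n-\nabla\rho$ is flat at $c$, and at $c$
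\[ \Omega=\big(e_\gamma(\rho)+b_\gamma(\rho)\,\delta\big)\,dS,\qquad\mbox{where }\ \delta:=\dv n-\kappa(\rho).\]}

\pf Let $c$ be a density point of $R_\gamma$, and let $\equiv$ denote equality modulo forms flat at $c$. Then $\alpha\equiv\alpha_\gamma(\rho)$, so $\lambda\equiv d\rho$ by (1.1.2) and (1.2.2). Using (1.1.1),
\[ \varpi\wedge\eta\equiv0,\qquad \Omega\equiv b_\gamma'(\rho)\,\lambda\wedge\eta+b_\gamma(\rho)\,\lambda\wedge\varpi .\]
Suppose $\lambda\wedge\eta\equiv0$. Since $\Omega\ne0$, the forms $\lambda,\varpi$ are then a coframe near $c$. The products of $\eta$ with both of them are flat, so $\eta\equiv0$. This contradicts $d\eta=\lambda\wedge\varpi\ne0$.

Hence $\lambda\wedge\eta$, which is the pull-back of $dS$, vanishes only on a null subset of $R_\gamma$. Where it does not vanish, $d\eta=(\dv n)\,dS$, and the formula follows.\done

\stmt{(1.3.2) Proposition}{There are $\gamma_j=(k_j,m_j)\in\Gamma$ with $k_j\to\infty$ and $\int_{R_{\gamma_j}}|\Omega|\le C/k_j$.}

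\pf At almost every point of $R_\gamma$ we have $dt\ne0$ and $d\cos\alpha=(b_\gamma'/\ell_\gamma')(\rho)\,dt$. By (1.2.3a), almost every loop thus belongs to at most $C$ of the sets $R_\gamma$. By (1.1.2), the measures of the $R_\gamma$ with $p\le k\le2p$ add up to $O(p)$. There are $\asymp p^2$ such $\gamma$, so one of them has measure $O(1/p)$.\done

\subsection{Osculating elements}

\stmt{(1.4.1) Proposition}{In the situation of Definition (0.2), $\Phi_h-\Phi_g\circ\varrho$ is flat at $x$. Each point of $M$ carries at most one osculating element.}

\pf For any unit vector field $n$ on a surface, $K=\dv(\nabla_nn-(\dv n)n)$. Take $n=\nabla\varrho/|\nabla\varrho|$. Modulo flat terms, $\nabla_nn\equiv0$ and
\[K_h\equiv-(\kappa'+\kappa^2)\circ\varrho=K_g\circ\varrho.\]
Also $\Delta_h(f\circ\varrho)\equiv-(f''+\kappa f')\circ\varrho=(\Delta_gf)\circ\varrho$ for every smooth $f(r)$. This proves the first claim. By (iii), $\Phi_h(x)$ then determines $\varrho(x)$, and $d\Phi_h(x)$ determines $d\varrho(x)$.\done

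\section{Isospectral sets}

\subsection{A priori bounds}

We need a finite order form of the compactness theorem of [O.P.S.2], and recall the argument. It rests on the following facts. A bar denotes the mean over the round sphere, and $h=e^{2u}g_0$.

\smallskip
(A) The area of $h$ and the number $\overline{|\nabla_0 u|^2}+2\bar u$ are spectral invariants. For the second this is Polyakov's formula for $\det\Delta$ [O.P.S.1].

(B) One has $\log\overline{e^{2u}}\le\overline{|\nabla_0 u|^2}+2\bar u$ for all $u$ [On], and $\log\overline{e^{2u}}\le\frac34\overline{|\nabla_0 u|^2}+2\bar u+C$ for balanced $u$ [Au].

(C) Write $\Tr e^{-t\Delta}\sim\sum\mathsf a_st^{s-1}$ and $E_s=\int|\nabla^{s-2}K|^2dS$. For $s\ge2$, $\mathsf a_s=c_sE_s+\int P_s\,dS$ with $c_s\ne0$. Here $P_s$ is a universal combination of contractions of $\nabla^{j_1}K\otimes\dots\otimes\nabla^{j_p}K$ with $p\ge3$ and $\sum j_i=2s-2p$ [O.P.S.2], [B.G.O].
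\smallskip

Suppose that $u$ is bounded in $L^\infty$ and $K$ in $L^2$. We claim that, for $s\ge3$,
\[ |\mathsf a_s-c_sE_s|+|E_s-\langle\Delta^{s-2}K,K\rangle|\le C_s(1+E_s)^{1-\frac1{2s-4}}. \tag{2.1.1}\]
Commuting derivatives shows that the second difference also has the form $\int P_s\,dS$. After integrating by parts we may assume that all $j_i\le s-3$. The Sobolev constants of $h$ are bounded, so interpolation gives
\[\|\nabla^jK\|_{L^p}\le C(1+E_s)^{(j+1-2/p)/(2s-4)}\qquad(j\le s-3).\]
In H\"older's inequality these exponents add up to $(2s-2-p)/(2s-4)$. Since $p\ge3$, this proves (2.1.1).

\stmt{(2.1.2) Proposition}{Let $N\ge2$. If $\phi$ ranges over a set bounded in $C^N$, then the elements of $\Iso(\phi)$ are uniformly bounded in the Sobolev space $H^N$.}

\pf By (A) and the second part of (B), $u\in\Iso(\phi)$ is bounded in $H^1$. By the first part of (B), $e^{u}$ is then bounded in each $L^p$, $p<\infty$. The invariant $\mathsf a_2$ bounds $Ke^u$ in $L^2(g_0)$. Hence $\Delta_0u=Ke^{2u}-1$ is bounded in $L^{3/2}$, so $u$ is bounded in $L^\infty$, and then in $H^2$. The invariants $\mathsf a_s$ with $s\le N$ are bounded, so (2.1.1) bounds $E_s$ for $s\le N$. Elliptic regularity for the same equation now bounds $u$ successively in $H^3,\dots,H^N$.\done

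\subsection{Genericity}

\stmt{(2.2.1) Proposition}{$\cS^*$ is residual in $\cS$.}

\pf (i) For each $j$, the condition that the zeros of $\kappa\kappa'$ in $|z|\le1-1/j$ have measure less than $1/j$ is open. It holds for polynomial $\phi$, since $\kappa$ is then analytic and unbounded.

(ii) For each $j$, the condition that $\Theta$ is nonconstant on $(0,\min(I_*,1/j))$ is open. In the isothermal coordinate $y=\int dr/a$, which does not depend on $\phi$,
\[\Theta(I)=2\int I\,(a^2-I^2)_+^{-1/2}dy.\]
Add to $\phi$ a small nonnegative bump supported away from the poles. For small $I$ this changes $\Theta(I)$ by a negative amount which tends to $0$ with $I$. If $\Theta$ was constant near $0$, it no longer is. So the condition is dense.

(iii) Exhaustion by compact sets shows that this is a $G_\delta$ condition. For $|z|<1$, the highest derivative of $\phi$ in $\Delta^jK(z)$ is $\phi^{(2j+2)}(z)$, and in $\partial_z\Delta^jK(z)$ it is $\phi^{(2j+3)}(z)$. In $\Delta^jK(\pm1)$ it is $\phi^{(j+1)}(\pm1)$, because
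\[\Delta_0(1\mp z)^l=-2l^2(1\mp z)^{l-1}+l(l+1)(1\mp z)^l.\]
In each case the highest derivative enters linearly with a nonzero coefficient. Replace $\phi$ by $\phi+P$, where $P$ is a polynomial of degree at most $15$. The $7$-jets of $P$ at two distinct points are arbitrary. So $\Phi(z)-\Phi(z')$, for $z\ne z'$, and $\partial_z\Phi(z)$, for $|z|<1$, are submersions to $\mathbb{R}^3$ as functions of $P$. There are at most two parameters $z,z'$, so for almost every $P$ neither expression has a zero.

(iv) This is Fort's argument [F]. The sets $\Iso(\phi)$ are nonempty. If $\phi_j\to\phi$ and $u_j\in\Iso(\phi_j)$, then by (2.1.2) a subsequence of $u_j$ converges in $C^\infty$. The limit is in $\Iso(\phi)$ by continuity of the eigenvalues. Fix a metric defining the topology of $C^\infty(M)$. It follows that $\phi\mapsto{\rm dist}(u,\Iso(\phi))$ is lower semicontinuous for each $u$, and hence continuous at each point of a residual set. Intersect these residual sets over a countable dense set of $u$. At a point of the intersection the function is continuous for every $u$, which gives (iv).\done

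\subsection{Ripples}

Fix $\phi\in\cS$, a real $A\in C_c^\infty(0,L)$ and an odd integer $N\ge15$. Write $\|A\|^2=\int A(r)^2dS_g$. For large $\omega$ put
\[ \hbar=1/\omega,\qquad v=2A(r)\cos\omega r,\qquad \phi_{N,\omega}=\phi+\omega^{-N}v .\]
This family is bounded in $C^N$, so $\Iso(\phi_{N,\omega})$ is bounded in $H^N$, uniformly in $\omega$. To $h=e^{2u}g_0$ we attach the real function
\[ w=\omega^{-1}\Delta_h^{(N-1)/2}K_h .\]
Fix $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and let $\Pi_\xi=\chi(\xi^{-2}\Delta_0)$ for $\xi>0$.

\stmt{(2.3.1) Proposition}{As $\omega\to\infty$, uniformly for $u\in\Iso(\phi_{N,\omega})$ and with norms in $L^2(h)$:\\
(a) $\|w\|^2\to2\|A\|^2$ and $\|(\hbar^2\Delta_h-1)w\|\to0$;\\
(b) $\|\omega^N(u-\Pi_{\epsilon\omega}u)-w\|\to0$ for each sufficiently small $\epsilon>0$.\\
The same holds for $u=\phi_{N,\omega}$, in which case $w=v+O(\hbar)$.}

\pf (a) For $u=\phi_{N,\omega}$, differentiation gives $w=v+O(\hbar)$, and this estimate persists under $\hbar\nabla$ and $(\hbar\nabla)^2$. So for this metric the three numbers
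\[ \langle(\hbar^2\Delta)^jw,w\rangle=\omega^{-2j-2}\langle\Delta^{N-1+j}K,K\rangle,\qquad j=0,1,2,\]
tend to $2\|A\|^2$. By (2.1.1), this is equivalent to
\[\omega^{-2j-2}\mathsf a_{N+1+j}\to2c_{N+1+j}\|A\|^2,\]
which is a statement about the spectrum. The three limits therefore hold for $u\in\Iso(\phi_{N,\omega})$ as well. Expanding $\|(\hbar^2\Delta_h-1)w\|^2$ gives (a).

(b) Since $u$ is bounded in $H^N$, we have
\[e^{(N+1)u}w=\omega^N(\hbar^2\Delta_0)^{(N+1)/2}u+O(\hbar)\]
in $L^2$. Thus, with $q(E)=(1-\chi(E/\epsilon^2))E^{-(N+1)/2}$,
\[ \omega^N(u-\Pi_{\epsilon\omega}u)=q(\hbar^2\Delta_0)\big(e^{(N+1)u}w\big)+o(1).\]
By (a), $(\hbar^2\Delta_0-e^{2u})(fw)\to0$ whenever $f$ is bounded in $C^2$. Hence
\[\tilde q(\hbar^2\Delta_0)(fw)=\tilde q(e^{2u})fw+o(1)\]
for $\tilde q(E)=(1+E)^{-1}$. By iteration it holds for the powers of this function, and by uniform approximation it holds for $\tilde q=q$. Finally $q(e^{2u})e^{(N+1)u}=1$ if $\epsilon$ is small.\done

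\section{The wave trace away from the length spectrum}

A {\it test} is a pair $(\beta,\psi)$ of real smooth functions on an open interval in $(0,\infty)$, with $\beta$ compactly supported, $\psi'>0$ and $\psi''\neq0$. It is {\it admissible} for $h$ if $\psi'(\supp\beta)$ contains no length of a closed geodesic of $h$, iterates included. For $h=e^{2u}g_0$ we define the spectral invariant
\[ Z(u)=\Tr\Big(\beta e^{-i\psi/\hbar}\Big)(\hbar\sqrt{\Delta_h}).\]
First order perturbation theory gives
\[ dZ(u)y=\hbar^{-2}\int y\,F_u\,dS_h,\qquad F_u(x)=\hbar V(x,x),\]
where $V$ is the kernel of the function $(i\tau\psi'\beta-\hbar\tau\beta')e^{-i\psi/\hbar}$ of $\tau=\hbar\sqrt{\Delta_h}$.

\subsection{Linearization}

For $u,u'$ bounded in $L^\infty$ we have
\[ |(dZ(u)-dZ(u'))y|\le C\omega^6\|u-u'\|_\infty\|y\|_\infty. \tag{3.1.1}\]
To see this, write $dZ(u)y=\Tr(yf(P_u))$, where $P_u=\hbar^2e^{-2u}\Delta_0$, and $f$ has fixed compact support and $\|f\|_{C^3}=O(\omega^4)$. For bounded nonreal $\zeta$,
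\[(P_u-\zeta)^{-1}-(P_{u'}-\zeta)^{-1}=(P_u-\zeta)^{-1}(1-e^{2u'-2u})P_{u'}(P_{u'}-\zeta)^{-1}\]
has norm $O(\|u-u'\|_\infty|{\rm Im}\,\zeta|^{-2})$. The Helffer--Sj\"ostrand formula gives $\|f(P_u)-f(P_{u'})\|\le C\omega^4\|u-u'\|_\infty$. Both operators have rank $O(\omega^2)$, and (3.1.1) follows.

Condition (iv) gives no rate of convergence, so the low frequencies of a perturbation of $h$ may be much larger than its ripple. The next proposition shows that $Z$ does not see them.

\stmt{(3.1.2) Proposition}{Let the test be admissible for $e^{2u_0}g_0$. There is $\epsilon_0>0$ such that for all $N\ge15$, $C>0$ and $0<\epsilon\le\epsilon_0$,
\[ \omega^{N-2}Z(u)=\int\omega^N(u-\Pi_{\epsilon\omega}u)\,F_u\,dS_h+o(1)\qquad(\omega\to\infty),\]
uniformly over smooth $u$ with $\|u-u_0\|_{C^1}\le\epsilon_0$ and $\|u\|_{H^N}\le C$.}

\pf Put $u'=\Pi_{\omega^{3/4}}u$. Both $u-u'$ and $u-\Pi_{\epsilon\omega}u$ are $O(\omega^{-3(N-2)/4})$ in $H^2$, hence in $L^\infty$. By (3.1.1),
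\[ Z(u)=Z(u')+dZ(u')(\Pi_{\epsilon\omega}u-u')+dZ(u)(u-\Pi_{\epsilon\omega}u)+O(\omega^{9-3N/2}).\]
The error is $o(\omega^{2-N})$ since $N\ge15$. For large $\omega$ we have $\|u'-u_0\|_{C^1}\le2\epsilon_0$ and $\|u'\|_{C^{j+2}}\le C_j\omega^{3j/4}$ for all $j\ge0$. So the first two terms on the right are $O(\hbar^\infty)$, by Lemma (6.1) of the Appendix.\done

\subsection{The kernel on the diagonal}

By a {\it Lagrangian state} we mean, modulo $O(\hbar^\infty)$, a finite sum of integrals
\[(2\pi\hbar)^{-l/2}\int_{\mathbb{R}^l}e^{i\varphi(x,\zeta)/\hbar}b(x,\zeta;\hbar)\,d\zeta\]
with nondegenerate phases and compactly supported classical amplitudes of order $0$. We use the following standard facts [D], [G.S]. Such a state $F$ is bounded in $L^2$. Its wave front set lies in the image of the associated Lagrangian immersion $\iota$. The squared modulus of its principal symbol is a smooth density $\varsigma$ on the Lagrangian. If $\iota$ is injective on the support, then
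\[ \langle\Op_\hbar(q)F,F\rangle=\int q\circ\iota\;d\varsigma+O(\hbar),\qquad q\in C_c^\infty(T^*M). \tag{3.2.1}\]

\stmt{(3.2.2) Proposition}{Let the test be admissible for $h=e^{2u}g_0$. The set $\Lambda'=\{c\in\Lambda_h:t\in\psi'(\supp\beta)\}$ is compact. Define $\tau$ near $\Lambda'$ by $\psi'(\tau)=t$. Then $F_u$ is a Lagrangian state supported on $\Lambda'$, with phase $\tau t-\psi(\tau)$ and with
\[ \iota=2\tau\sin\alpha\;n,\qquad \varsigma=\frac{\tau^3\psi'(\tau)^2\beta(\tau)^2}{\pi^2|\psi''(\tau)|}\,\frac{|\Omega|}{\sin2\alpha}.\]
If $\beta\ge0$, its symbol is $\varsigma^{1/2}$ up to Maslov factors. If $u_j\to u$ in $C^\infty$ and $\hbar_j\to0$, then $F_{u_j}$ is bounded in $L^2$. If also $\iota$ is injective on $\Lambda'$, this sequence has the semiclassical defect measure $\iota_*\varsigma$.}

\pf Extend $\psi(\sqrt E)$ from a neighborhood of the support to a real $\tilde\psi\in C_c^\infty(0,\infty)$. Then $\tilde\psi(\hbar^2\Delta_h)$ is a semiclassical pseudodifferential operator with zero subprincipal symbol. The operator $V$ is its time one propagator, composed with an operator of principal symbol $i\tau\psi'\beta$, where $\tau=|\xi|$. So $V$ is a semiclassical Fourier integral operator [G.S], [Zw]. Its canonical transformation moves a covector of norm $\tau$ the distance $t=\psi'(\tau)$ along its geodesic. The phase is the action $\tau t-\psi(\tau)$. Up to Maslov factors, the symbol of the kernel $2\pi\hbar V$ is $\tau\psi'\beta\,|dx\,d\xi|^{1/2}$.

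By admissibility, the part of the support of the symbol lying over the diagonal contains no closed geodesic. It therefore consists of two disjoint compact sets, $\Lambda'$ and its time reversal. The symmetry $V(x,y)=V(y,x)$ exchanges them, so they contribute equally to $V(x,x)$.

Near $\Lambda'$, use as coordinates on the graph a loop $c$, the position $s$ of the initial point along $c$, and the length $t$. Then
\[|dx\,d\xi|=\tau|\psi''|^{-1}|\Omega|\,ds\,dt.\]
In normal coordinates at the corner, $(s,t)\mapsto c(s+t)-c(s)$ has Jacobian of modulus $\sin2\alpha\ne0$ at the loop. Thus the graph is transverse to the diagonal. A nondegenerate phase for $V$ then stays nondegenerate on setting $y=x$. The squared symbol of the restriction is obtained by removing $ds\,dt$ and dividing by the Jacobian. The associated covector is $\tau\dot c(t)-\tau\dot c(0)=\iota(c)$. Doubling the symbol gives the stated formulas.

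The phases and amplitudes depend continuously on $u\in C^\infty$, and the remainders, including that of (3.2.1), are uniform along a convergent sequence $u_j$. This gives the last two statements.\done

\section{Proof of the Main Lemma}

Let $g=e^{2\phi}g_0\in\cS^*$. We may assume $h=e^{2u}g_0$ with $u\in\Iso(\phi)$. Fix a band $B$, with $\Gamma$ as in \S1.2. From now on $SM$ is the unit bundle of $h$.

\subsection{Tests tuned to a family of loops}

Let $\gamma\in\Gamma$, and let $A\ge0$ be smooth and supported in the interior of $B$. The function $\tau_\gamma=1/(2\sin\alpha_\gamma)$ has nonzero derivative, so we may define $\psi$ by
\[ \psi(\tau_\gamma(r))=\tau_\gamma(r)\ell_\gamma(r)-r .\]
Since $\tau_\gamma\ell_\gamma'=1$, we get $\psi'(\tau_\gamma)=\ell_\gamma$, and hence $\psi''\neq0$. Define the smooth function $\beta\ge0$ by
\[ \frac{\tau^3\psi'(\tau)^2\beta(\tau)^2}{\pi^2|\psi''(\tau)|}=\frac{A(r)^2\sin2\alpha_\gamma(r)}{|e_\gamma(r)|}\qquad\mbox{at }\tau=\tau_\gamma(r).\]
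For this test, the phase in (3.2.2) is the label $\rho$, and $|\iota|=\sin\alpha/\sin\alpha_\gamma(\rho)$. So $\iota$ is a unit vector exactly at the resonant loops, and there
\[ \iota=n,\qquad \varsigma=A(\rho)^2\,|\Omega|/|e_\gamma(\rho)|. \tag{4.1.1}\]

Call a compact interval $J\subset B$ {\it $\gamma$-small} if:

\smallskip
(S1) $\ell_\gamma(J)$ contains no length of a closed geodesic of $g$ or $h$;

(S2) $\iota$ is injective on the loops of $h$ with label in $J$;

(S3) every $\gamma$-resonant loop of $g$ with label in $J$ and base point in $\{r\in J\}$ belongs to $\Lambda_\gamma$.
\smallskip

Almost every $r\in B$ lies in the interior of a $\gamma$-small interval. Indeed, the length spectrum of a smooth metric is closed, and it has measure zero by Sard's theorem on the spaces of broken geodesics. This gives (S1) near almost every $r$. Near such an $r$ the label is a proper function on $\Lambda_h$. The immersion $\iota$ is injective on $\{\rho=r\}$, because $(n,\alpha,t)$ determines the loop. It is therefore injective on a neighborhood of this compact set, which gives (S2). Finally (S3) follows from (1.2.3b), since the resonant loops form a compact set and $\Lambda_\gamma$ is open.

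\stmt{(4.1.2) Proposition}{For each $A$ there is a measure $\mu_A$ on $SM$, invariant under $n\mapsto-n$ and of mass $2\|A\|^2$, with the following property. For every $\gamma$ such that $\supp A$ lies in a $\gamma$-small interval, and every continuous $q>0$ on $SM$,
\[ 2\|A\|^2\le\int q\,d\mu_A+\int_{R_\gamma}\frac{A(\rho)^2}{q(n)}\,\frac{|\Omega|}{|e_\gamma(\rho)|}.\]}

\pf Enumerate these $\gamma$. By (S1) their tests are admissible for both $g$ and $h$.

We first compute on $g$, for one test and fixed $N$. By (3.2.2), (4.1.1) and (1.2.2), the family $\Lambda_\gamma$ contributes to $F_\phi$ the term $A(r)e^{i\omega r}+O(\hbar)$, times a constant of modulus one. By (S3), the image under $\iota$ of the remaining loops of $\Lambda'$ misses the wave front set $\{\pm\partial_r:r\in\supp A\}$ of $v$. Hence $|\int vF_\phi\,dS_g|\to\|A\|^2$. Apply (3.1.2) and (2.3.1) to $\phi_{N,\omega}$, and use (3.1.1) to replace $dZ(\phi_{N,\omega})v$ by $dZ(\phi)v$. The error in (2.3.1b) is harmless here, since in fact $\omega^N(1-\Pi_{\epsilon\omega})\phi_{N,\omega}=v+O(\hbar^\infty)$ for small $\epsilon$. We obtain
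\[ \omega^{N-2}|Z(\phi_{N,\omega})|\to\|A\|^2\qquad(\omega\to\infty). \tag{4.1.3}\]

Now take $N_j=2j+15$. Choose $\epsilon_j$ small enough for (2.3.1b), and for (3.1.2) with $u_0=u$ and the first $j$ tests. Then choose $\omega_j\ge j$ so large that the errors in (2.3.1), (3.1.2) and (4.1.3) are below $1/j$ for these tests. The constant $C$ in (3.1.2) is taken to be the $H^{N_j}$ bound of \S2.3.

The functions $\phi_j=\phi_{N_j,\omega_j}$ tend to $\phi$ in $\cS$. By (iv), there are $u_j\in\Iso(\phi_j)$ with $u_j\to u$ in $C^\infty$. Let $h_j$ and $w_j$ be the corresponding metrics and functions. Fix one test. For large $j$, Proposition (3.1.2) applies to $u_j$, and $F_{u_j}$ is bounded in $L^2$. Since $Z(u_j)=Z(\phi_j)$, we conclude that
\[ \Big|\int w_jF_{u_j}\,dS_{h_j}\Big|\to\|A\|^2. \tag{4.1.4}\]

Pass to a subsequence, independent of $\gamma$, along which $w_j$ has a defect measure $\mu_A$. By (2.3.1a) no mass escapes to infinite frequency, and $\mu_A$ is carried by $SM$ and has mass $2\|A\|^2$. It is even because $w_j$ is real.

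For fixed $\gamma$, along a further subsequence the pair $(w_j,F_{u_j})$ has a nonnegative matrix valued defect measure. By (S2) and (3.2.2) its diagonal entries are $\mu_A$ and $\iota_*\varsigma$. The off-diagonal entry $\mu'$ is absolutely continuous with respect to $\mu_A$, so it is carried by $SM$. There positivity gives $2|\mu'|\le q\mu_A+q^{-1}\iota_*\varsigma$. By (4.1.4), $|\mu'(SM)|=\|A\|^2$. Integrate and use (4.1.1).\done

\subsection{Attaching the labels}

Let $X=SM\times B$. Let $\nu_\gamma$ be the image under $(n,\rho):R_\gamma\to X$ of the finite measure $|\Omega|/|e_\gamma(\rho)|$.

\stmt{(4.2.1) Proposition}{There is a measure $\mu$ on $X$, of mass $2|B|$ and invariant under $(n,r)\mapsto(-n,r)$, such that
\[ 2|B|\le\int q\,d\mu+\int q^{-1}d\nu_\gamma \]
for all $\gamma\in\Gamma$ and all Borel functions $q$ lying between two positive constants.}

\pf Divide $B$ into $p$ equal intervals $J_i$ with midpoints $r_i$. Choose $0\le A_i\le1$ supported in the interior of $J_i$, with $\sum\|A_i\|^2\ge|B|-1/p$. Let $\mu$ be a weak limit point of $\sum_i\mu_{A_i}\otimes\delta_{r_i}$ as $p\to\infty$, where $\delta_{r_i}$ is the point mass.

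Fix $\gamma$ and a continuous $q>0$. The total area of the $J_i$ which are not $\gamma$-small tends to $0$. Apply (4.1.2) to each of the others, with the function $q(\cdot,r_i)$. Summing and letting $p\to\infty$ gives the inequality. A Borel $q$ is a limit, $(\mu+\nu_\gamma)$-almost everywhere, of continuous functions with the same bounds.\done

\subsection{Completion of the proof}

By (1.3.1), after removing a null set from $R_\gamma$, its image $Y_\gamma\subset X$ is a Borel set covered by countably many graphs of smooth local sections $x\mapsto(n(x),\rho(x))$. On $Y=\bigcup_\gamma Y_\gamma$ define the $\sigma$-finite measure
\[ \mathfrak m(W)=\int_M\#\{\mbox{points of }W\mbox{ over }x\}\,dS_h(x).\]
Two sections have the same derivatives at almost every point where they agree. Thus $\delta=\dv n-\kappa(\rho)$ is defined $\mathfrak m$-almost everywhere on $Y$, {\it independently of $\gamma$}. Proposition (1.3.1) says that
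\[ \nu_\gamma=\mathbf 1_{Y_\gamma}\Big|1+\frac{b_\gamma}{e_\gamma}\,\delta\Big|\,\mathfrak m. \tag{4.3.1}\]

Let $Y^0=\{\delta=0\}$. At almost every point of $Y^0$, both $n-\nabla\rho$ and $\dv n-\kappa(\rho)$ are flat, so the point is an osculating element. Delete an $\mathfrak m$-null Borel set from $Y$ and the $Y_\gamma$, so that all points of $Y^0$ are osculating elements and $\mu|_Y$ is absolutely continuous with respect to $\mathfrak m$. Formula (4.3.1) is unaffected. By (1.4.1), $Y^0$ projects injectively to $M$. In particular it is disjoint from its image under $n\mapsto-n$. Therefore
\[ \mu(Y^0)\le|B|,\qquad \nu_\gamma(Y^0)\le\mathfrak m(Y^0). \tag{4.3.2}\]

Take the sequence $\gamma_j$ of (1.3.2), for which $\nu_{\gamma_j}(X)\le C$, and put $W_j=Y_{\gamma_j}\setminus Y^0$. Since $|b_{\gamma_j}/e_{\gamma_j}|\to\infty$ uniformly, (4.3.1) shows that $\mathfrak m(W_j\cap\{|\delta|>\epsilon\})\to0$ for each $\epsilon>0$. By absolute continuity,
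\[\limsup_j\mu(W_j)\le\mu(\{0<|\delta|\le\epsilon\}).\]
Letting $\epsilon\to0$, we get $\mu(W_j)\to0$.

Apply (4.2.1) to $\gamma_j$, with $q=1$ on $Y^0$, $q=Q$ on $W_j$, and $q=1/Q$ on the rest of $X$, where $\nu_{\gamma_j}$ vanishes. With (4.3.2) this gives
\[ 2|B|\le|B|+\mathfrak m(Y^0)+Q\mu(W_j)+\frac{2|B|+C}{Q}.\]
Let $j\to\infty$ and then $Q\to\infty$. We find $\mathfrak m(Y^0)\ge|B|$.

So for every band $B$ there is a subset of $M$, of $h$-area at least $|B|$, whose points carry osculating elements $(n,r)$ with $r\in B$. By (1.4.1), disjoint bands give disjoint subsets. By (i), there are finite families of disjoint bands whose total area is arbitrarily close to the area of $g$. Since $g$ and $h$ have the same area, $h$ osculates $g$ almost everywhere.\done

\section{Proofs of the Final Lemma and of Theorem I}

\noindent{\bf (5.1) Proof of the Final Lemma}: By (1.4.1) and density, $\Phi_h(M)$ lies in the arc $\Phi_g([0,L])$. By (iii), $\varrho=\Phi_g^{-1}\circ\Phi_h$ is continuous on $M$, and it is smooth on the nonempty open set $U=\varrho^{-1}((0,L))$. At a point of osculation it has the same Taylor series as the function in Definition (0.2). Hence
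\[ |\nabla\varrho|=1,\qquad\dv\nabla\varrho=\kappa(\varrho)\]
on a dense subset of $U$, and so on all of $U$.

Thus $\varrho:U\to(0,L)$ is a proper submersion. The flow of $\nabla\varrho$ identifies a component $U_1$ of $U$ with $(0,L)\times S^1$, and $h=dr^2+f(r,\theta)^2d\theta^2$ with $\partial_r\log f=\kappa$. Taking $\theta\in\mathbb{R}/2\pi\mathbb{Z}$ proportional to arc length on one level curve, we get $f=c\,a(r)$ for a constant $c>0$.

As $r\to0$, the level curves in $U_1$ shrink to a point $p$, and the curves $\theta={\rm const}$ are unit speed geodesics issuing from $p$. For small $r$ the level curve is an embedded circle contained in the geodesic circle of radius $r$ about $p$, so the two coincide. Comparing lengths as $r\to0$ gives $c=1$. The same reasoning applies as $r\to L$, with a point $p'\neq p$. The set $U_1\cup\{p,p'\}$ is open and compact, hence equals $M$. So $g$ and $h$ are isometric off two points. The isometry extends to a distance preserving bijection, which is smooth by the Myers--Steenrod theorem.\done

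\noindent{\bf (5.2) Proof of Theorem I}: The first assertion is (2.2.1). The spectrum determines the dimension and the number of components, and in dimension two it determines the Euler characteristic. So $M$ is diffeomorphic to $S^2$, and the Main Lemma and the Final Lemma apply.\done

\section{Appendix}

Here we prove the form of the Poisson relation used in (3.1.2). The argument is the usual one, by positive commutators. We include it because the metric depends on $\hbar$ and is not bounded in $C^\infty$.

\stmt{(6.1) Lemma}{Let $(\beta,\psi)$ be admissible for $e^{2u_0}g_0$. There is $\epsilon_0>0$ with the following property. Suppose that $\|u'-u_0\|_{C^1}\le2\epsilon_0$ and $\|u'\|_{C^{j+2}}\le C_j\hbar^{-3j/4}$ for all $j\geq0$. Suppose that $\|y\|_\infty\le C$ and that $y$ lies in the spectral subspace $\{\hbar^2\Delta_0\le\epsilon_0^2\}$. Let $f(\tau^2)=\tilde\beta(\tau)e^{-i\psi(\tau)/\hbar}$, with $\tilde\beta$ smooth and supported in $\supp\beta$. Then $\Tr(yf(P_{u'}))=O(\hbar^\infty)$, uniformly in $u'$ and $y$.}

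\pf Conjugating by $e^{u'}$, we replace $P_{u'}$ by $P=\hbar^2e^{-u'}\Delta_0e^{-u'}$, which is self-adjoint on $L^2(g_0)$. Put $p=e^{-2u'}|\xi|_0^2$ and $p_0=e^{-2u_0}|\xi|_0^2$, and let $\Psi_s$ be the Hamilton flow of $p_0$.

We use the calculus of symbols which lose $\hbar^{-3/4}$ under each $x$-derivative and nothing under $\xi$-derivatives. It is the semiclassical form of the class $S_{1,3/4}$. Composition, elliptic parametrices and the sharp G\aa rding inequality hold in it with a gain of $\hbar^{1/4}$ [H, Ch.~18]. The symbol $p$ and its derivatives up to order two belong to this class. The operators denoted by $Q$ below have compactly supported symbols independent of $\hbar$ and $u'$.

\smallskip
{\it Propagation.} Let $J\subset(0,s_0]$ be compact, and suppose $\Psi_s(\WF Q_1)\cap\WF Q_2=\emptyset$ for $s\in J$. We claim that, if $\epsilon_0$ is small,
\[ Q_2e^{-isP/\hbar}Q_1=O(\hbar^\infty),\qquad s\in J. \tag{6.2}\]
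Choose a proper smooth function $G\ge0$ on $T^*M$ which vanishes near $\bigcup_{s\in J}\Psi_{-s}(\WF Q_2)$ and is at least $4$ on $\WF Q_1$. Put $G_s=G\circ\Psi_{-s}+s/s_0$. For small $\epsilon_0$ we have $(\partial_s+H_p)G_s>0$ on the compact set $\{G_s\le4,\ 0\le s\le s_0\}$.

Take smooth nonincreasing functions $\chi_j$, equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$, with $\chi_j=1$ near $\supp\chi_{j+1}$. Then $q_j=\chi_j(G_s)$ satisfies $(\partial_s+H_p)q_j^2\le0$. Let $U(s)=e^{-isP/\hbar}Q_1U_0$ with $\|U_0\|=1$. The sharp G\aa rding inequality gives
\[ \frac d{ds}\|\Op_\hbar(q_{j+1})U\|^2\le C_j\hbar^{1/4}\|\Op_\hbar(q_j)U\|^2+O(\hbar^\infty).\]
At $s=0$ all these norms are $O(\hbar^\infty)$. By induction $\|\Op_\hbar(q_j)U\|^2=O(\hbar^{j/4})$ for $j\ge0$. For $s\in J$, each $q_j$ equals $1$ near $\WF Q_2$, and (6.2) follows.

\smallskip
{\it The trace.} Write $f(E)=\int\hat f(s)e^{-isE/\hbar}ds$. Then $\hat f=O(\hbar^{-1})$, and $\hat f=O(\hbar^\infty\langle s\rangle^{-\infty})$ outside any compact neighborhood $J$ of the values of $\psi'(\tau)/2\tau$ on $\supp\tilde\beta$. On $\{p_0=\tau^2\}$, the map $\Psi_s$ advances along geodesics by the distance $2\tau s$. Split $\tilde\beta$ by a partition of unity. By admissibility we may then assume that no $\Psi_s$, $s\in J$, has a fixed point in a compact neighborhood $\Sigma$ of $\{p_0\in\supp f\}$.

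Choose finitely many $Q_i$ with small wave front sets in $\Sigma$, whose sum is microlocally the identity near $\{p_0\in\supp f\}$. The operator $f(P)$ has rank $O(\hbar^{-2})$. For small $\epsilon_0$, the elliptic estimate for the eigenfunctions of $P$ gives $f(P)=\sum f(P)Q_i+O(\hbar^\infty)$ in trace norm.

Choose $Q_i'$ microlocally equal to the identity near $\WF Q_i$, and $Q_i''$ microlocally equal to the identity near $\WF Q_i'$. If these sets are small enough, $\Psi_s(\WF Q_i)$ misses $\WF Q_i''$ for all $s\in J$. Multiplication by $y$ shifts frequencies by at most $\epsilon_0$, so $Q_i'y=Q_i'yQ_i''+O(\hbar^\infty)$ when $\epsilon_0$ is small. By cyclicity of the trace,
\[ \Tr(yf(P)Q_i)=\Tr(Q_i'y\,Q_i''f(P)Q_i)+O(\hbar^\infty),\]
and this is $O(\hbar^\infty)$ by (6.2). Only finitely many smallness conditions were imposed on $\epsilon_0$, and none of them involves $C$ or the $C_j$.\done

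\end{document}
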